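\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\eps{\epsilon}
\newcommand\Bz{\mathcal{B}}
\newcommand\poly{\mathrm{poly}}
\newcommand\dist{\mathop{\rm dist}}
\newcommand\la{\mathsf{a}}
\newcommand\lb{\mathsf{b}}
\newcommand\lc{\mathsf{c}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{Triangulating the solutions of a polynomial system with few degrees of freedom in time linear in the B\'ezout number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This article concerns the real solutions of $n$ polynomial equations in $n+k$ variables, where $k$ is fixed and $n$ is arbitrary. We give a randomized algorithm that triangulates the solution set of a nondegenerate instance. Its cost is linear in the B\'ezout number and polynomial in $n$, the degrees, and the \emph{logarithm} of the condition number. The exponent of the B\'ezout number is optimal. If a point on each component is supplied, the B\'ezout number disappears from the bound. It is replaced by the least number of rational patches of moderate degree that approximate the solution set, so the algorithm is within a polynomial factor of the best such mesh on every instance.
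\end{abstract}

\section{Introduction}

We study the problem of describing the whole solution set of $n$ real polynomial equations in $N=n+k$ bounded variables, possibly subject to inequalities. The number $k\ge1$ of degrees of freedom is fixed. The case $k=1$ includes the intersection of two surfaces. The configuration spaces of linkages with many joints and low mobility are examples with large $n$.

Srijuntongsiri and Vavasis \cite{SV} defined a condition number for $k=1$ and used it to bound the running time of a subdivision algorithm. They asked for an analysis that counts the pieces directly, for guarantees in finite precision, for an algorithm that accepts concise input, and for an extension to $k>1$. Behind these questions is a more basic one: how much must it cost to find all the solutions and connect them correctly? Equations of degrees $d_1,\ldots,d_n$ can have $\Bz=d_1\cdots d_n$ components, so the cost is at least this B\'ezout number. Published bounds are far larger. Those for numerical methods contain a power of the condition number, and those for symbolic methods contain $\Bz^6$ already for curves. They are reviewed in Section~\ref{sec:other}.

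Our first contribution is an algorithm that attains the lower bound up to a polynomial factor. Let $L$ bound the number of variables and inequalities, the degrees, the length of the coefficients, and the logarithm of the condition number defined in Section~\ref{sec:cond}. At cost $\Bz\cdot L^{O(1)}$, the algorithm returns a simplicial complex homeomorphic to the solution set, together with rational patches that approximate the set to accuracy $2^{-L}$. For $n$ quadrics the cost is $2^nL^{O(1)}$. Afterwards, the component containing a given solution can be identified at cost $L^{O(1)}$.

Our second contribution is a bound for each individual instance. Suppose that the solution set can be closely approximated by $M$ rational patches of degree $\Delta$, and that one point on each component is known. Then the same output is obtained at cost $M(L\Delta)^{O(1)}$, apart from a polynomial cost for each given point. The algorithm knows neither the patches nor $M$ nor $\Delta$. Both results are stated in Theorem~\ref{thm:main}.

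The algorithm, described in Sections~\ref{sec:algo} and~\ref{sec:imp}, takes Taylor steps of high order. We introduce polynomially many hypersurfaces, called walls, on which a Taylor coefficient of the solution set has a prescribed value. From any solution, a single Taylor step reaches a wall. After $k$ steps we reach a point on $k$ walls, and B\'ezout's theorem counts such points. The central fact, Theorem~\ref{thm:cover}, is that the solutions near any one rational patch lead to only polynomially many of these points, and that they can be listed. It lets us join the patches without comparing all pairs, and it also gives the comparison with the best mesh.

Cutting a set according to its derivatives is the idea behind the parametrization lemma of Yomdin \cite{Y87} and Gromov \cite{Gromov}. Approximation to accuracy $\eps$ with complexity polynomial in $\log(1/\eps)$, in fixed ambient dimension, is developed by Yomdin \cite{Y14} and by Binyamini and Novikov \cite{BN}. Other borrowed tools are credited where they are used.

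We now state the problem precisely. The input consists of $f=(f_1,\ldots,f_n)$, of total degrees $d_1,\ldots,d_n$, and $g=(g_1,\ldots,g_s)$. The set to be described is
\[
S=\{x\in\R^N: f(x)=0,\ g(x)\ge0\}.
\]
The setting of \cite{SV} is $k=1$ with $g$ consisting of the $x_i$ and $1-x_i$. An instance has \emph{size} $L$ if $N$, $s$ and all degrees are at most $L$, the monomial coefficients are rational numbers bounded by $2^L$ with a common denominator at most $2^L$, and condition (R) of Section~\ref{sec:cond} holds. The algorithm receives $L$ and the degrees. It uses $f$ and $g$ only by evaluating them at rational points with $L^{O(1)}$ bits, so their representation is immaterial. \emph{Cost} means the number of such evaluations plus the number of bit operations on a random access machine.

\section{The theorem of Kantorovich and Taylor steps}
\label{sec:kant}

We write $\norm{\cdot}$ for the infinity norm and $|\cdot|$ for the Euclidean norm. The symbol $\poly$ stands for $L^{O(1)}$, and $\Lambda$ for a quantity of the form $2^{\poly}$ that may change from line to line. To choose a parameter \emph{small} is to set it to $2^{-L^c}$ for a sufficiently large constant $c$. Implied exponents depend on $k$ and on the parameters already chosen, but not on the one being chosen. There are $O(k)$ choices, so in the end all exponents depend on $k$ alone.

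A polynomial map in $\poly$ variables is \emph{tame} if its degree is at most $\poly$ and its coefficients are at most $\Lambda$. On a ball of radius $\Lambda$, such a map and its derivatives of any fixed order are bounded by $\Lambda$. Cramer's rule and Kantorovich's theorem (see \cite[Section~2]{SV}) therefore give the following.

\begin{lemma}\label{lem:kant}
Let $\Phi:\C^q\to\C^q$ be tame, $\norm{x}\le\Lambda$ and $|\det\Phi'(x)|\ge1/\Lambda$. There is $\beta=1/\Lambda$, depending only on these bounds, such that $\norm{\Phi(y)-\Phi(y')}\ge\beta\norm{y-y'}$ on the closed ball $\bar B(x,\beta)$, and $\Phi$ has a holomorphic inverse from $\bar B(\Phi(x),\beta^2)$ into $\bar B(x,\beta)$. The inverse is real if $\Phi$ and $x$ are. Newton's method started at $x$ converges quadratically to each of its values.
\end{lemma}

Steps of length $\beta^2$ are too short for our purpose. The next lemma allows a step whose length depends only on finitely many Taylor coefficients. The conditioning affects the order of the step and not its length.

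\begin{lemma}\label{lem:taylor}
Let $H:\C^q\times\C\to\C^q$ be tame and $0<h\le1$. Let $x(u)$, $0\le u\le u_1\le h/4$, be a continuous solution of $H(x(u),u)=0$ along which $\norm{x}\le\Lambda$ and $|\det\partial_xH|\ge1/\Lambda$. Suppose that its Taylor coefficients at $0$ satisfy $\norm{a_l}h^l\le\Lambda$ for $l\le r$. Then there is $\Lambda_0=2^{\poly}$, independent of $r$, such that for $r$ above a threshold of size $\poly$,
\[
\Big\|x(u)-\sum_{l\le r}a_lu^l\Big\|\le\Lambda_02^{-r}\qquad(0\le u\le u_1).
\]
\end{lemma}

\begin{proof}
The Taylor polynomial $\hat x$ is bounded by $\Lambda$ on the complex disc $|u|\le h/2$. Hence so is $H(\hat x(u),u)$, which vanishes to order $r+1$ at $0$. By the Schwarz lemma it is at most $\Lambda2^{-r}$ for $|u|\le h/4$. By Lemma~\ref{lem:kant}, whenever $\norm{\hat x(u)-x(u)}$ is at most $\beta$, it is at most $\Lambda2^{-r}/\beta<\beta$. This difference is continuous and vanishes at $0$, so the bound holds throughout.
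\end{proof}

\section{A condition number of a polynomial system with $k$ degrees of freedom}
\label{sec:cond}

Suppose that $g$ includes the faces of the unit cube, and scale $f$ and each $g_j$ so that the largest Bernstein coefficient has norm $1$. For $I\subseteq\{1,\ldots,s\}$ let $F_I=(f,(g_j)_{j\in I})$, and put
\[
\kappa=\max_I\ \max_{x\in[0,1]^N}\ \min\Big\{\frac1{\norm{F_I(x)}},\ \norm{F_I'(x)^\dagger}\Big\}.
\]
The pseudoinverse is given infinite norm when the rows are dependent. The term $I=\emptyset$ is the condition number of \cite{SV}. The maximum over $I$ follows B\"urgisser, Cucker and Lairez \cite{BCL}. It is needed because a tangency with the boundary makes the topology unstable.

We use only the following consequence of a bound on $\kappa$.
\begin{itemize}
\item[(R)] If $\norm{f(x)}\le2^{-L}$ and $g(x)\ge-2^{-L}$, then $x\in[-1,2]^N$. Moreover, for $I=\{j:g_j(x)\le2^{-L}\}$, the matrix $F_I'(x)$ has independent rows and least singular value at least $2^{-L}$.
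\end{itemize}
Let $d$ be the largest degree. The first and second derivatives on $[-1,2]^N$ are at most $2^{O(Nd)}$. Comparing $x$ with the nearest point of the cube therefore shows that (R) holds for some $L=O(Nd+\log(2+\kappa))$ and for all larger $L$.

Write $S_\delta=\{f=0,\ g\ge-\delta\}$ and $V=S_{2^{-L}}$.

\begin{lemma}\label{lem:geom}
Let $0\le\delta\le2^{-L-1}$.
\begin{enumerate}
\item For small $\zeta$, every $x$ with $\norm{f(x)}\le\zeta$ and $g(x)\ge-\delta-\zeta$ lies within $\Lambda\zeta$ of $S_\delta$.
\item There is a smooth vector field $\xi$ on $V$, tangent to $\{f=0\}$, with $\norm{\xi}\le\Lambda$ and $g_j'\xi\ge1$ wherever $g_j\le2^{-L-1}$. Its flow deforms $S_\delta$ onto $S$ along paths of length at most $\Lambda\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $I$ as in (R), and complete $F_I$ to a square map by orthonormal linear forms orthogonal to its gradients at $x$. Lemma~\ref{lem:kant} gives $y$ within $\Lambda\zeta$ of $x$ with $f(y)=0$ and $g_j(y)=\max(g_j(x),-\delta)$ for $j\in I$. The other $g_j$ remain positive.

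For the second part, solve $f'\xi=0$ and $g_j'\xi=2$ for $j\in I$ at each point of $V$. Extend each solution locally and combine the extensions by a partition of unity. Along the flow, $\min_jg_j$ grows at rate at least $1$ while it is below $2^{-L-1}$.
\end{proof}

All our random choices rest on one lemma. \emph{With high probability} means that the failure probability can be made less than any prescribed $1/\Lambda$. A set is \emph{$q$-thin} if, for every $\theta\le1$, it is covered by $\Lambda\theta^{-q}$ sets of diameter $\theta$.

\begin{lemma}\label{lem:avoid}
Let $Z$ be $q$-thin and let $\chi:Z\to\R^{q+1}$ be a random $\Lambda$-Lipschitz map. Suppose that $\Pr(\norm{\chi(z)}\le\theta)\le\Lambda\theta^{q+1}$ for each $z$ and $\theta$. Then with high probability $\norm{\chi}\ge1/\Lambda$ on $Z$.
\end{lemma}

\begin{proof}
If $\norm{\chi}\le\theta$ somewhere, then $\norm{\chi}\le2\theta$ at one of $\Lambda\theta^{-q}$ fixed points. This has probability at most $\Lambda\theta$. Choose $\theta$ small.
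\end{proof}

The proof uses the hypothesis at a single scale. Our random numbers can therefore be drawn from dyadic grids with $\poly$ bits. As a first application, every input is close to one of polynomial size. So the algorithm can be run on an arbitrary input, with no knowledge of $\kappa$, at the price of a tiny perturbation.

\begin{theorem}\label{thm:smooth}
Let $f,g$ satisfy the requirements for size $L$ except (R), and let $g$ include the faces of the cube. Add to each polynomial an affine function with independent uniform coefficients in $[-4^{-L},4^{-L}]$. With high probability the new instance has size $\poly$.
\end{theorem}

\begin{proof}
The perturbed faces still confine $x$ to $[-1,2]^N$. Fix $I$ with $|I|\le k+1$. Apply Lemma~\ref{lem:avoid} to $(x,u)\mapsto(F_I(x),F_I'(x)^Tu)$, where $x\in[-1,2]^N$ and $u$ is a unit vector in $\R^{n+|I|}$. The linear coefficients of the row with largest $|u_i|$ randomize the second component, and the constant terms randomize the first. The resulting lower bound gives the singular value estimate for $|I|\le k$. For $|I|=k+1$ some $u$ has $F_I'(x)^Tu=0$, so the bound says that $k+1$ inequalities are never nearly active together.
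\end{proof}

\section{Performance of other algorithms}
\label{sec:other}

The analysis of \cite{SV} bounds the side of the smallest cube below by a multiple of $\kappa^{-2}$, which permits on the order of $\kappa^{2(n+1)}$ cubes. Some power of $\kappa$ is unavoidable for that method. The equation $(x_2-1/3)^2=\theta^2$ has $\kappa=\Theta(\theta^{-2})$, and separating its two lines takes $\Omega(1/\theta)$ dyadic squares, although two patches describe them exactly.

The grid algorithms of Cucker, Krick and Shub \cite{CKS} and of \cite{BCL} compute homology for all $k$. The bound in \cite{BCL} is $((s+N)d\kappa)^{O(N^2)}$, with a different normalization of $\kappa$. Boissonnat, Kachanovich and Wintraecken \cite{BKW} trace a manifold from seed points in time polynomial in $N$ and in the reciprocal of a uniform mesh width. That width must resolve the smallest feature.

Symbolic methods need no condition number, but they have large exponents. Islam, Poteaux and Pr\'ebet \cite{IPP} count the components of a curve of degree $D$, given by a parametrization with $\ell$-bit coefficients, in $\tilde O(D^6+D^5\ell)$ bit operations. Generically $D=\Bz$. Rocchi and Safey El Din \cite{RS} describe the components with a bound containing $d^{7n}$. The roadmaps of Safey El Din and Schost \cite{SS} cost $(nd)^{O(n\log(k+1))}$. Projecting to $\R^{2k+1}$ and triangulating there gives an exponent of $\Bz$ that grows exponentially with $k$. For fixed $n$ these methods take polynomial time, so the interest of our first bound lies in its growth with $n$.

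The factor $\Bz$ cannot be reduced. If $f_i$ is the Chebyshev polynomial of degree $d_i$ in $2x_i-1$, the solutions in the unit cube form $\Bz$ disjoint $k$-cubes, and the instance has size $O(Nd)$.

\section{The Taylor-Wall algorithm}
\label{sec:algo}

Let $\Omega=[-k-2,k+2]^N$. Given a system $F=(f,w_1,\ldots,w_j)$ with $j\le k$, a \emph{chart of level $j$} is a map $\Phi=(F,x_{i_1},\ldots,x_{i_{k-j}})$ from $\R^N$ to $\R^N$. The appended coordinates are called \emph{free}. Put $J=\det\Phi'$ and
\[
Z(\Phi,\eta)=\{x\in\Omega:F(x)=0,\ |J(x)|\ge\eta\}.
\]
If $\Phi$ is tame and $\eta\ge1/\Lambda$, this set is $(k-j)$-thin. Indeed, it is covered by $\Lambda$ balls as in Lemma~\ref{lem:kant}, and in each ball its points are $\Lambda$-Lipschitz functions of the free coordinates. By (R) and the Cauchy--Binet formula, the sets $Z(\Phi,\eta_0)$ of level $0$ cover $V$ for a small $\eta_0$.

Where $J(x)\ne0$, expand the local inverse in a direction $e$:
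\[
\Phi^{-1}(\Phi(x)+ue)=\sum_{l\ge0}a_l(x;e)u^l .
\]
When $e$ is the last unit vector we write $a_l(x)$, with entries $a_{l,i}(x)$. For $j<k$ the corresponding path changes the last free coordinate and keeps the rest of $\Phi$ fixed. Each level $j<k$ has a threshold $\eta=\eta_j$ and an order $r=r_j$. The \emph{Taylor step} of the chart is
\[
T(x,u)=\sum_{l\le r}a_l(x)u^l .
\]
Its \emph{monitors} are $\eta/J$ and the functions
\[
\rho^la_{l,i},\qquad 0\le l\le r,\quad 1\le i\le N,\quad \rho\in\{(1+1/r)^{-\mu}:\mu=0,\ldots,r^2\}.
\]
For each level draw an affine function $\alpha$ on $\R^N$ with independent uniform coefficients of absolute value at most $1/(400(N+1)(k+2))$. Then $|\alpha|\le1/400$ on $\Omega$. The \emph{walls} of the chart are the polynomials
\[
w=J^{2r}(b+\alpha-c),
\]
where $b$ is a monitor and $c$ is a multiple of $1/200$ in $[-k-3,k+3]$. The charts of the systems $(F,w)$ are the \emph{successors} of $\Phi$.

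A \emph{flag} is a sequence $\Phi_0,\ldots,\Phi_k$ in which $\Phi_0$ is a chart of $f$ and each later chart is a successor of the previous one. There are $\poly$ flags. A \emph{label} $\la$ is a flag together with a rational point $v$. Its \emph{patch} is the rational map
\[
\phi_\la(u_0,\ldots,u_{k-1})=T_0(T_1(\cdots T_{k-1}(v,u_{k-1})\cdots,u_1),u_0).
\]

\begin{flushleft}\textbf{Algorithm TW}:\end{flushleft}
\begin{enumerate}
\item Form the flags.
\item For each flag, solve the square system $\Phi_k=0$ numerically and round the solutions. This gives a set $\mathcal A$ of labels.
\item Restrict each patch to its part near $S$, and project it to $\R^{4k+1}$ by one random linear map.
\item For each label, list the labels that are needed near its patch. Use the lists to trim the patches so that each is close to only $\poly$ others.
\item Blend the trimmed patches into one semialgebraic set $\tilde S$, and triangulate $\tilde S$ piece by piece.
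\end{enumerate}
If a point on each component is given, step 2 is replaced by a search that starts from these points. Steps 3--5 and the search are specified in Section~\ref{sec:time}, together with their analysis.

\section{Implementation details}
\label{sec:imp}

We use the following classical facts about semialgebraic sets in a \emph{fixed} number of variables \cite[Chapters 5, 7, 11--14]{BPR}. The number of connected components is polynomial in the number and degrees of the defining polynomials. For rational coefficients, three tasks take polynomial bit complexity: eliminating quantifiers, finding a point in each component, and triangulating a compact set compatibly with given subsets. The triangulation comes with quantifier-free descriptions of its curved simplices.

\subsection{Computing with patches}

In general, a \emph{patch} is a rational map into $\R^N$ whose number of variables is bounded in terms of $k$. Its image is taken over all real points where its common denominator is nonzero. It is \emph{short} if its coefficients are rational and its degree and bit length are at most $\poly$.

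Call a tame polynomial \emph{evaluable} if its coefficients have a common denominator at most $\Lambda$ and its values at points with $\poly$ bits cost $\poly$. By interpolation we can evaluate its derivatives and homogeneous parts, evaluate it at complex points, and substitute a short patch into it. We never expand it in all $N$ variables.

If $\Phi$ is evaluable and $1\le l\le\poly$, then $J^{2l-1}a_l(x;e)$ is an evaluable polynomial. To see this, write the path as $x+Jz$ and put $u=J^2u'$. Its equation becomes
\[
z=\mathrm{adj}\,\Phi'(x)\,(u'e-Q),\qquad Q=J^{-2}\big(\Phi(x+Jz)-\Phi(x)-J\Phi'(x)z\big).
\]
Here $Q$ is a polynomial in $x,J,z$ whose terms have degree at least two in $z$. So $l$ iterations on truncated power series yield the coefficient of $u'^l$ in $z$, which is $J^{2l-1}a_l$. The recursion $(l+1)a_{l+1}=a_l'a_1$ shows that the degree, and the logarithms of the coefficients and denominators, increase by at most $\poly$ with each $l$. By induction on the level, all walls are evaluable. A patch $\phi_\la$ is short, and costs $\poly$ to compute, when $v$ has $\poly$ bits.

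The next lemma sharpens an approximation by a patch to any accuracy.

\begin{lemma}\label{lem:polish}
For a chart $\Phi$ and $\eta\ge1/\Lambda$ there is a radius $\eps_*=1/\Lambda$ with the following property. For every patch $\phi$ of degree at most $\Delta$ and every $q\le\poly$, there is a patch $\psi$ of degree at most $\Delta\cdot\poly$ such that each $y\in Z(\Phi,\eta)$ within $\eps_*$ of the image of $\phi$ is within $2^{-q}$ of the image of $\psi$. The radius does not depend on $q$ or $\phi$. If $\phi$ is short, then $\psi$ is short and costs $\poly$ to compute.
\end{lemma}

\begin{proof}
Let $x$ be the map $\phi$ with its free coordinates replaced by new variables. Put $\psi=\sum_{l\le q}a_l(x;e)$ with $e=(-F(x),0)$. Given $y$, choose the variables so that $\norm{x-y}\le2\eps_*$ and $x$ has the same free coordinates as $y$. Then $e=\Phi(y)-\Phi(x)$ has norm at most $\Lambda\eps_*$. For small $\eps_*$, Lemma~\ref{lem:kant} shows that $\Phi^{-1}(\Phi(x)+ue)$ is holomorphic and within $1$ of $x$ for $|u|\le2$, and equals $y$ at $u=1$. Cauchy's estimate gives $\norm{a_l}\le2^{-l}$ for $l\ge1$.
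\end{proof}

\subsection{Solving the square systems}

We use the classical total degree homotopy. Predictors of higher order have been studied, for example, in \cite{TVV,GL}. What we need is a bound on the number of steps summed over all paths.

\begin{lemma}\label{lem:solve}
Let $G:\C^N\to\C^N$ be evaluable, with degrees at most $D_1,\ldots,D_N\ge1$, and let $D=\prod D_i$. Let $\eta\ge1/\Lambda$ and $q\le\poly$. At cost $D\cdot\poly$ one can compute $D$ points that, with high probability, include a $2^{-q}$-approximation of every zero of $G$ in $\Omega$ with $|\det G'|\ge\eta$.
\end{lemma}

\begin{proof}
Define
\[
H_i(x,t)=tG_i(x)+(1-t)(x_i^{D_i}-1)+c_{i0}+\sum_jc_{ij}x_j+\sum_jc'_{ij}x_j^{D_i},
\]
with independent coefficients uniform in a small complex square around $0$. By Lemma~\ref{lem:kant}, there are $D$ simple zeros at $t=0$, near the tuples of roots of unity. Also, each wanted zero of $G$ is within $2^{-q-1}$ of a simple zero at $t=1$.

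\emph{Conditioning.} Apply Lemma~\ref{lem:avoid} to the parts of degree $D_i$ of the $H_i$, for $t\in[0,1]$ and for $x$ of norm $1$ having a coordinate equal to $1$. The domain is $(2N-1)$-thin and the target is $\R^{2N}$. These parts therefore have norm at least $1/\Lambda$. Hence all zeros with $t\in[0,1]$ satisfy $\norm{x}\le R$, where $1\le R\le\Lambda$.

Next apply the lemma to $(H,\partial_xH\cdot u)$, with $\norm{x}\le R$ and with $u$ normalized as $x$ was before. The domain is $(4N-1)$-thin and the target is $\R^{4N}$. So $|\det\partial_xH|\ge1/\Lambda$ at all these zeros. The starting zeros thus continue along $D$ disjoint paths $x^\nu(t)$, which by B\'ezout's theorem end at all the isolated zeros for $t=1$.

\emph{Marked points.} Take the irreducible curves in $\mathbb P^N\times\mathbb P^1$ that contain the paths, and let $X$ be the normalization of their union. The equations have bidegrees $(D_i,1)$. By the bihomogeneous B\'ezout inequality, a form of bidegree $(m,m')$ has at most $D(mN+m')$ zeros, with multiplicity, on the components of $X$ where it is not identically zero.

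Mark a point $\mathfrak p\in X$ with finite $t$ if $t$ is ramified there, or if some $x_i$ takes one of the values $2R,3R,\infty$. Let $e_{\mathfrak p}$ be the ramification index of $t$. We claim that
\begin{equation}\label{eq:marked}
\sum_{\mathfrak p\ \mathrm{marked}}e_{\mathfrak p}\le D\cdot\poly .
\end{equation}
The three values are taken at $D\cdot\poly$ points, so it suffices to bound $\sum(e_{\mathfrak p}-1)$. Work in a standard affine chart of $\mathbb P^N$ containing the image of $\mathfrak p$, with a local parameter $z$ such that $t=t(\mathfrak p)+z^{e_{\mathfrak p}}$. Write $H(x,t)-H(y,t)=M(x,y,t)(x-y)$ with a polynomial matrix $M$, so that $M(x,x,t)=\partial_xH$. For each $e_{\mathfrak p}$th root of unity $\varpi\ne1$, the points $x(z)$ and $x(\varpi z)$ are distinct zeros for the same $t$ when $z\ne0$ is near $0$. So $\det M(x(z),x(z'),t(z))$ vanishes on the $e_{\mathfrak p}-1$ lines $z'=\varpi z$. Setting $z'=z$ shows that $\det\partial_xH$ vanishes to order at least $e_{\mathfrak p}-1$. This determinant has degree $\poly$ and is not identically zero on the component. Summing over the $N+1$ charts proves \eqref{eq:marked}.

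\emph{Radii.} Let $\rho_\nu(t)\le1$ be the largest radius of an open disc about $t$ that lifts to $X$ through $x^\nu(t)$ without meeting a marked point. Lemma~\ref{lem:kant}, applied to $(H,t)$, gives $\rho_\nu\ge1/\Lambda$. The function $\rho_\nu$ is $1$-Lipschitz. If $\rho_\nu(t)<1$, some radius of the disc lifts to an arc ending at a marked point $\mathfrak p$. The segment from $t$ to $t(\mathfrak p)$ has at most $e_{\mathfrak p}$ such lifts. Hence
\[
\sum_\nu\frac1{\rho_\nu(t)}\le D+\sum_{\mathfrak p\ \mathrm{marked}}\frac{e_{\mathfrak p}}{\max(|t-t(\mathfrak p)|,1/\Lambda)} .
\]
By \eqref{eq:marked}, the integral of the left side over $[0,1]$ is at most $D\cdot\poly$.

\emph{Tracking.} On the lifted disc, $(x_i-2R)/R$ omits $0$ and $1$ and has modulus at most $3$ at the center. Schottky's theorem gives $\norm{x}\le CR$ on the half disc, for an absolute constant $C\ge1$. The Taylor coefficients of the path therefore satisfy $\norm{a_l}\le CR(2/\rho_\nu)^l$.

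Compute $a_0,\ldots,a_r$ to $\poly$ bits, and take the largest power of two $h\le1$ for which the computed values satisfy $\norm{a_l}h^l\le2CR$. Then $h\ge\rho_\nu/4$. Advance by $h/4$, or to $t=1$ if that is nearer. For a suitable $r\le\poly$, Lemma~\ref{lem:taylor} shows that Newton's method converges from the predicted point to the same path. Every step except the last contributes at least $1/17$ to $\int dt/\rho_\nu$. So there are $D\cdot\poly$ steps in all, each of cost $\poly$.
\end{proof}

\subsection{Triangulating a union of sets}

\begin{lemma}\label{lem:union}
Fix $p$. Let $U_1,\ldots,U_M\subset\R^p$ be compact semialgebraic sets, each given by a formula of length and degree at most $\ell$. Suppose that each comes with a list of at most $\ell$ indices including all the sets it meets. Then a simplicial complex homeomorphic to $\bigcup U_i$ can be computed in time $M(\ell\log2M)^{O(1)}$.
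\end{lemma}

\begin{proof}
We construct compact sets $\bigcup U_i=Y_p\supseteq\cdots\supseteq Y_{-1}=\emptyset$ with $\dim Y_j\le j$, and partition $Y_j\setminus Y_{j-1}$ into $j$-cells.

Given $Y_j$, let $O_i$ be the interior in $Y_j$ of $(Y_j\cap U_i)\setminus\bigcup_{i'<i}U_{i'}$. These sets are disjoint and cover $Y_j$ up to a set of dimension less than $j$. Triangulate $Y_j\cap U_i$ compatibly with $O_i$ and with the closures of the cells of higher dimension. The open $j$-simplices in $O_i$ are the $j$-cells \emph{owned} by $i$. They are open in $Y_j$. Removing all of them leaves a compact set $Y_{j-1}$ of dimension less than $j$.

The boundary of a $j$-cell misses all $j$-cells, so it lies in $Y_{j-1}$. By compatibility it is a union of later cells. Each closed cell is a homeomorphic image of a simplex. The cells therefore form a regular CW complex, which is homeomorphic to the order complex of its face poset \cite{Bjorner}.

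In each of the $p+1$ rounds, the computation for $i$ involves only the sets that meet $U_i$ and the cells owned by their neighbors. By induction, each index owns $\ell^{O(1)}$ cells with formulas of size $\ell^{O(1)}$. The faces of a cell are owned by neighbors of its owner, and chains of faces have at most $p+1$ members. So the order complex is obtained within the same bound.
\end{proof}

\section{Time complexity analysis}
\label{sec:time}

We first show that a wall is always one Taylor step away, and that the step can be reversed.

\begin{lemma}\label{lem:wall}
Let $\Phi$ be a chart of level $j<k$ and $\eta\ge1/\Lambda$. Let $r\le\poly$ be sufficiently large, and then choose $\eta'$ small. With high probability the following holds. For every $y\in Z(\Phi,\eta)$ with $\norm{y}\le k+1$ there are a successor $\Phi^+$, a point $y'\in Z(\Phi,\eta/2)\cap Z(\Phi^+,\eta')$ and $u\in[0,1]$ such that $\norm{y'-y}\le1/100$ and
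\begin{equation}\label{eq:both}
\norm{y'-T(y,u)}\le\Lambda_02^{-r},\qquad\norm{y-T(y',-u)}\le\Lambda_02^{-r}.
\end{equation}
Here $\Lambda_0=2^{\poly}$ does not depend on $r$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:kant} gives $\norm{a_l(y)}\le\beta^{-2l}$ for $l\ge1$, and the least available scale $\rho$ is at most $2^{-r}\le\beta^2$. So there is a largest available $\rho$ with $\rho^l\norm{a_l(y)}\le1$ for $1\le l\le r$. For some $l\ge1$ and $i$ we have
\begin{equation}\label{eq:third}
|\rho^la_{l,i}(y)|>1/3 .
\end{equation}
If $\rho<1$, this follows from maximality and $(1+1/r)^r<3$. If $\rho=1$, it holds because one entry of $a_1$ equals $1$.

Follow the path $x(u)$ from $y$ along which the last free coordinate increases, until it first meets a wall. Up to that time each $b+\alpha$ stays between consecutive multiples of $1/200$. So each monitor changes by at most $1/100$. The coordinates and $\eta/J$ are monitors. Hence the path stays within $1/100$ of $y$, remains in $Z(\Phi,\eta/2)$, and can be continued.

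Suppose that no wall is met for $u\le\rho/8$. Along the path,
\[
\frac{d}{du}\,\rho^{l-1}a_{l-1,i}=\frac l\rho\,\rho^la_{l,i}.
\]
By \eqref{eq:third} the right side has constant sign and modulus above $0.32/\rho$. The monitor on the left then changes by more than $0.04$, a contradiction. Thus a wall is first met at $y'=x(u)$ with $u\le\rho/8$. At both $y$ and $y'$ we have $\rho^l\norm{a_l}\le2$ for all $1\le l\le r$. Applying Lemma~\ref{lem:taylor} from each end gives \eqref{eq:both}.

It remains to choose $\Phi^+$. Let $\partial_i$ be the partial derivatives with respect to the free coordinates in the coordinate system $\Phi$. For each wall, apply Lemma~\ref{lem:avoid} on $Z(\Phi,\eta/2)$ to the $k-j+1$ functions $b+\alpha-c$ and $\partial_i(b+\alpha)$. They are randomized by the constant term of $\alpha$ and its coefficients on the free coordinates. Hence some $|\partial_i(b+\alpha)|$ is at least $1/\Lambda$ at $y'$. Replacing that free coordinate by $w$ gives a successor whose determinant at $y'$ is $\pm J^{2r+1}\partial_i(b+\alpha)$. Its modulus is at least $1/\Lambda$.
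\end{proof}

The next theorem is the core of the analysis. It uses (R) only to know that $V$ is bounded and that $f'$ is well conditioned on $V$. For the unit cube it therefore needs only the condition number of \cite{SV}.

\begin{theorem}\label{thm:cover}
There is $\eps_0=1/\Lambda$ such that, for every $\eps=1/\Lambda$, the parameters of the walls can be chosen so that the following holds with high probability. There is a map $\nu$ from $V$ to labels with three properties.
\begin{enumerate}
\item Each $y\in V$ is within $\eps$ of the image of $\phi_{\nu(y)}$.
\item A set of $\Bz\cdot\poly$ labels containing $\nu(V)$ can be computed at cost $\Bz\cdot\poly$.
\item For every real patch $\phi$ of degree at most $\Delta$, the points of $V$ within $\eps_0$ of its image have at most $(L\Delta)^{O(1)}$ distinct labels. If $\phi$ is short, a list $\Gamma(\phi)$ containing these labels can be computed at cost $\poly$.
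\end{enumerate}
\end{theorem}

\begin{proof}
Choose the parameters for $j=0,\ldots,k-1$ in turn. Given $\eta_j$, let $\eps_j$ be a radius that serves in Lemma~\ref{lem:polish} for all charts of level $j$ and the threshold $\eta_j/2$. In particular $\eps_0$ does not depend on $\eps$. Choose $r_j$ so that the error in \eqref{eq:both} is at most
\[
\gamma_j=\min\Big(\frac{\eps_j}2,\ \frac{\eps}{(k+1)K_0\cdots K_{j-1}}\Big).
\]
Let $1\le K_j\le\Lambda$ be such that $\norm{T_j(x,u)-T_j(y,u)}\le K_j\norm{x-y}$ whenever $y\in Z(\Phi_j,\eta_j/2)$, $\norm{x-y}\le1/K_j$ and $|u|\le1$. Take $\eta_{j+1}$ from Lemma~\ref{lem:wall}.

For each $y\in V$, apply that lemma $k$ times. Fix the resulting flag, the points $y=y_0,y_1,\ldots,y_k$, and the steps $u_j$. Since $\norm{y_j}\le2+j/100$, the lemma applies at each level.

Each $\Phi_k$ has B\'ezout number $\Bz\cdot\poly$, so the sets $Z(\Phi_k,\eta_k)$ have $\Bz\cdot\poly$ points in all. Lay down a randomly shifted grid of mesh $\eps/((k+1)K_0\cdots K_{k-1})$. With high probability all these points are at distance at least $1/\Lambda$ from the boundaries of its cells. Define $\nu(y)$ to be the flag of $y$ together with the center $v$ of the cell containing $y_k$. Any sufficiently accurate approximation of $y_k$ determines $v$. Part 2 now follows from Lemma~\ref{lem:solve}.

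For part 1, put $x_k=v$ and $x_j=T_j(x_{j+1},-u_j)$. The second inequality of \eqref{eq:both} gives, by downward induction,
\[
\norm{x_j-y_j}\le\gamma_j+K_j\norm{x_{j+1}-y_{j+1}}\le\frac{(k+1-j)\,\eps}{(k+1)K_0\cdots K_{j-1}} .
\]
So $x_0$, which lies in the image of $\phi_{\nu(y)}$, is within $\eps$ of $y$.

For part 3, fix a flag. Consider all $y$ with this flag that lie within $\eps_0$ of the image of $\phi$. We claim that for each $j$ and each $q\le\poly$ there is one patch $\psi_j$, of degree at most $\Delta\cdot\poly$, whose image passes within $2^{-q}$ of all the corresponding $y_j$.

For $j=0$ this is Lemma~\ref{lem:polish}. Given the claim for $j$, use it with $2^{-q}<\eps_j/(2K_j)$. Form the patch $T_j(\psi_j,u)$, which has one more variable. By the first inequality of \eqref{eq:both}, its image passes within $\eps_j$ of each $y_{j+1}$. As $y_{j+1}\in Z(\Phi_j,\eta_j/2)$, Lemma~\ref{lem:polish} improves this to any desired accuracy. This proves the claim.

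Let $\beta$ serve in Lemma~\ref{lem:kant} on $Z(\Phi_k,\eta_k)$. Choose $\sigma$ small, then $q$ large, and consider
\[
W=\{\theta:\psi_k(\theta)\text{ is defined and }\norm{\Phi_k(\psi_k(\theta))}\le\sigma\}.
\]
For each $y_k$, some point of $W$ maps into $\bar B(y_k,\beta)$. On the boundary of that ball, $\norm{\Phi_k}\ge\beta^2>\sigma$. So the whole component of that point maps into the ball, and hence to within $\sigma/\beta$ of $y_k$. Thus every point of this component determines the label.

The set $W$ has boundedly many variables, so it has $(L\Delta)^{O(1)}$ components. If $\phi$ is short, we sample each component, evaluate $\psi_k$ there, and round the values that lie in $\Omega$. Repeating this for all flags gives $\Gamma(\phi)$.
\end{proof}

We abbreviate $\Gamma(\phi_\la)$ to $\Gamma(\la)$. A rational point $x$ is a constant patch, so $\Gamma(x)$ is also defined. The lists may contain labels outside $\nu(V)$, which do no harm.

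To pass to a fixed dimension we use a quantitative form of Whitney's projection argument; compare \cite{BW}. Put $p=4k+1$.

\begin{lemma}\label{lem:proj}
Let $A$ be a $p\times N$ matrix with independent uniform entries in $[-1/(pN),1/(pN)]$. With high probability there is $\lambda=1/\Lambda$ such that
\[
\lambda|y-y'|\le|Ay-Ay'|\le|y-y'|\qquad(y,y'\in V).
\]
\end{lemma}

\begin{proof}
Cover $V$ by $\Lambda\theta^{-2k}$ sets of diameter $\theta^2$. The direction of a secant of length at least $\theta$ is determined to within $\Lambda\theta$ by the two sets containing its ends. The direction of a shorter secant is within $\Lambda\theta$ of the $k$-dimensional space $\ker f'(y)$, for any $y\in V$ in the set containing one end. So the unit secant directions form a $4k$-thin set. Apply Lemma~\ref{lem:avoid} to $A$ on this set.
\end{proof}

Now choose $\delta,\omega,\tau,\eps',\zeta,\eps$ small, in this order, after $\eps_0$ and $\lambda$. Use Theorem~\ref{thm:cover} with this $\eps$. Distances in $\R^p$ are Euclidean. Put $S^+=S_\delta$ and
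\[
P_\la=\{x\in\mathrm{image}\,\phi_\la:\ \norm{f(x)}\le\zeta,\ g(x)\ge-\delta-\zeta\}.
\]
Each $AP_\la\subset\R^p$ has a quantifier-free description computable at cost $\poly$. Lemmas~\ref{lem:geom} and~\ref{lem:proj} and Theorem~\ref{thm:cover} give three properties.
\begin{itemize}
\item[(P1)] Each $x\in P_\la$ has a point $y\in S^+$ with $|x-y|\le\eps'$.
\item[(P2)] Each $y\in S^+$ has a point $x\in P_{\nu(y)}$ with $|x-y|\le\eps'$.
\item[(P3)] If $y\in S^+$ and $\dist(Ay,AP_\la)\le4\omega$, then $\nu(y)\in\Gamma(\la)$.
\end{itemize}
For (P3), note that (P1) and Lemma~\ref{lem:proj} place $y$ within $6\omega/\lambda\le\eps_0$ of $P_\la$.

A \emph{seed set} is a finite set of rational points, with $\poly$ bits, that comes within $\eps_0$ of every component of $S$.

\begin{lemma}\label{lem:seed}
From a seed set $E$, a set of labels containing $\nu(S^+)$ can be computed at cost $(|E|+|\nu(S^+)|)\cdot\poly$.
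\end{lemma}

\begin{proof}
Start with $\mathcal C=\bigcup_{x\in E}\Gamma(x)$, and process each label $\la$ that enters $\mathcal C$ once, as follows. Test whether every point of $\bigcup_{\lb\in\Gamma(\la)}AP_\lb$ within $2\omega$ of $AP_\la$ is within $2\eps'$ of $AP_\lc$ for some $\lc\in\Gamma(\la)\cap\mathcal C$. If not, add $\Gamma(\la)$ to $\mathcal C$. A test costs $\poly$.

Suppose that a test fails at $z$. By (P1) there is $y\in S^+$ with $|Ay-z|\le\eps'$. Then $\nu(y)\in\Gamma(\la)$ by (P3), and $\nu(y)\notin\mathcal C$ by (P2). So each failure adds a new member of $\nu(S^+)$. This proves the cost bound.

Suppose that $y\in S^+$ and $\dist(Ay,AP_\la)\le\omega$. Then $\nu(y)\in\Gamma(\la)$. After $\la$ has been processed, $Ay$ is therefore within $3\eps'$ of $Y=\bigcup_{\lc\in\mathcal C}AP_\lc$, whatever the outcome of the test. At termination, the continuous function $\dist(Ay,Y)$ on $S^+$ takes no value in $(3\eps',\omega]$. Each component of $S^+$ contains a component of $S$, so the seeds make this function at most $\eps'$ somewhere on each component. It is thus at most $3\eps'$ everywhere. By (P3), $\bigcup_{\lc\in\mathcal C}\Gamma(\lc)$ contains $\nu(S^+)$.
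\end{proof}

Let $\mathcal A$ be a computed set of labels containing $\nu(S^+)$, and intersect all lists with $\mathcal A$. Many patches may still pass through one point. We trim them by setting
\[
P'_\la=\{x\in P_\la:\ \la\in\Gamma(\lb)\text{ for every }\lb\in\Gamma(\la)\text{ with }\dist(Ax,AP_\lb)\le3\omega\}.
\]

\begin{lemma}\label{lem:trim}
Property (P2) holds for the sets $P'_\la$. If $x\in P'_\la$, $x'\in P'_\lc$ and $|Ax-Ax'|\le2\omega$, then $\lc\in\Gamma(\lb)$ for some $\lb\in\Gamma(\la)$.
\end{lemma}

\begin{proof}
Take $y$ and $x$ as in (P2). If $\dist(Ax,AP_\lb)\le3\omega$, then $\nu(y)\in\Gamma(\lb)$ by (P3). So $x$ survives the trimming.

For the second statement, take $y\in S^+$ within $\eps'$ of $x$ and put $\lb=\nu(y)$. By (P3), $\lb$ belongs to both $\Gamma(\la)$ and $\Gamma(\lc)$. Also $\dist(Ax',AP_\lb)\le2\omega+2\eps'\le3\omega$. Since $x'$ survived, $\lc\in\Gamma(\lb)$.
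\end{proof}

The trimmed patches do not fit together exactly, so their union $X=\bigcup_\la AP'_\la$ may have the wrong topology. We blend them by sup-convolution \cite{LL} and define a manifold by the vanishing of an approximate normal displacement, as in manifold reconstruction \cite{FMN,CC}.

Call $x\in\bigcup P'_\la$ a \emph{foot} of $w\in\R^p$ if $|w-Ax|\le\dist(w,X)+\eps'$. Let $\Pi(x)$ be the orthogonal projector onto $(A\ker f'(x))^\perp$, and put $h(x)=(Ax,\Pi(x),g(x))$. For each scalar entry $h_i$ define
\[
\tilde h_i(z)=\sup\Big\{h_i(x)-\frac{|z-w|^2}{2\tau}:\ |w-z|\le\frac\omega4,\ x\text{ a foot of }w\Big\}.
\]
Write $\tilde h=(\tilde y,\tilde M,\tilde g)$. Let $\tilde\Pi$ be the spectral projector of the symmetric matrix $\tilde M$ for its eigenvalues above $1/2$. Finally, put
\[
\tilde S=\{z:\ \dist(z,X)\le\omega/4,\ \ \tilde\Pi(z)(z-\tilde y(z))=0,\ \ \tilde g(z)\ge0\}.
\]

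\begin{lemma}\label{lem:model}
The set $\tilde S$ is homeomorphic to $S$.
\end{lemma}

\begin{proof}
If $S$ is empty, so are $S^+$, $X$ and $\tilde S$. Otherwise let $W_c$ be the open $c\omega$-neighborhood of $AS_{\delta/2}$.

\emph{Nearest points.} For $y,y'\in S^+$, the vector $y'-y$ is within $\Lambda|y'-y|^2$ of $\ker f'(y)$. By Lemma~\ref{lem:proj}, $|\Pi(y)(Ay'-Ay)|\le\Lambda|Ay'-Ay|^2$. As $\omega$ is small, every $v$ in the range of $\Pi(y)$ with $|v|\le2\omega$ satisfies
\begin{equation}\label{eq:growth}
|Ay+v-Ay'|^2\ge|v|^2+\tfrac12|Ay'-Ay|^2 .
\end{equation}
For $z\in W_2$, a minimizer $y\in S^+$ of $|z-Ay|$ is within $4\omega/\lambda$ of $S_{\delta/2}$. So $g(y)>-\delta$, and $z-Ay$ is in the range of $\Pi(y)$. By \eqref{eq:growth} the minimizer is unique; call it $\pi(z)$. The same inequality bounds the Hessian of the squared distance, in a chart, below by $1/\Lambda$. By the implicit function theorem, $h\circ\pi$ is smooth, with its first two derivatives bounded by $\Lambda$. By \eqref{eq:growth} again, every foot $x$ of $z$ is within $\Lambda\sqrt{\eps'}$ of $\pi(z)$. Hence $|h_i(x)-h_i(\pi(z))|\le\tau^3$.

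\emph{Accuracy of the blend.} Let $z\in W_1$ and $H=h_i\circ\pi$. On the ball $|w-z|\le\omega/4$, the function $H(w)-|z-w|^2/(2\tau)$ has Hessian at most $-1/(2\tau)$. Its maximizer $w^*$ is interior and satisfies $w^*-z=\tau\nabla H(w^*)$. Any pair $(w,x)$ that comes within $\tau^3$ of the supremum $\tilde h_i(z)$ has $|w-w^*|^2/(4\tau)\le3\tau^3$. So $(w-z)/\tau$ is within $\Lambda\tau$ of $\nabla H(z)$. Using such pairs at a point $z'\in W_1$ with $|z'-z|\le\tau^2$, and letting them approach the supremum, gives
\[
\tilde h_i(z')\ge\tilde h_i(z)+\langle\nabla H(z),z'-z\rangle-\Lambda\tau|z'-z| .
\]
Exchanging $z$ and $z'$ shows that $\tilde h_i-H$ is locally $\Lambda\tau$-Lipschitz on $W_1$. It is also bounded by $\Lambda\tau$. The spectral projector is a smooth function of a symmetric matrix near a projector, and $\Pi(\pi(z))$ fixes $z-A\pi(z)$. So the same two bounds hold for
\[
\mathcal E(z)=(z-A\pi(z))-\tilde\Pi(z)(z-\tilde y(z)).
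\]

\emph{The equation.} For $y\in S_{\delta/2}$, the map $v\mapsto\Pi(y)\mathcal E(Ay+v)$ is a contraction of the ball $|v|\le\omega/2$. Its fixed point $v(y)$ has norm at most $\Lambda\tau$ and is locally $\Lambda$-Lipschitz in $y$. Put $\Theta(y)=Ay+v(y)$. By \eqref{eq:growth}, $\pi(\Theta(y))=y$, so $\Theta$ is an embedding. The projector $\Pi(y)$ is injective on the range of a nearby projector. Hence $\Theta(y)$ is the only solution of $\tilde\Pi(z)(z-\tilde y(z))=0$ on the normal disc of radius $\omega/2$ at $Ay$.

Conversely, let $z\in\tilde S$, and take $y\in S^+$ with $|z-Ay|\le\omega/2$. The feet used in $\tilde g(z)$ are all within $O(\omega/\lambda)$ of $y$. As $\tilde g(z)\ge0$, this forces $g(y)\ge-\delta/2$, so $z\in W_1$. Then $g(\pi(z))\ge-\Lambda\tau$, and $z=\Theta(\pi(z))$. We conclude that
\[
\tilde S=\Theta(\{y\in S_{\delta/2}:\tilde g(\Theta(y))\ge0\}).
\]

\emph{The inequalities.} On $S_{\delta/2}$ put $m=\min_jg_j$ and $\tilde m=\min_j\tilde g_j\circ\Theta$. Each $\tilde g_j\circ\Theta-g_j$ is bounded by $\Lambda\tau$ and locally $\Lambda\tau$-Lipschitz. So in the collar $\{|m|\le\delta/2\}$, both $m$ and $\tilde m$ increase at rate at least $1/2$ along the field $\xi$ of Lemma~\ref{lem:geom}. The flow lines and the value of $m$ identify the collar with $\{m=0\}\times[-\delta/2,\delta/2]$. In this product, $\{\tilde m=0\}$ is the graph of a continuous function with values in the open interval. Rescaling each interval, and using the identity where $m\ge\delta/2$, maps $S=\{m\ge0\}$ homeomorphically onto $\{\tilde m\ge0\}$.
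\end{proof}

We can now prove the main result. For $\Delta\ge1$, let $M_\Delta(S)$ be the least number of rational maps from $\R^k$ to $\R^N$, of degree at most $\Delta$ and with arbitrary real coefficients, whose images together pass within $\eps_0/2$ of every point of $S$. Recall that $\eps_0=2^{-L^{O(1)}}$.

\begin{theorem}\label{thm:main}
Fix $k$. On every instance of size $L$, with probability at least $1-2^{-L}$, Algorithm TW has cost $\Bz\cdot L^{O(1)}$ and returns
\begin{enumerate}
\item a simplicial complex homeomorphic to $S$;
\item rational patches with semialgebraic domains in $\R^k$, whose union is within Hausdorff distance $2^{-L}$ of $S$;
\item a data structure that identifies, at cost $L^{O(1)}$, the component of any point of $S$ given to $L^{O(1)}$ bits.
\end{enumerate}
If a seed set $E$ is supplied, the same holds with cost
\[
|E|\cdot L^{O(1)}+\min_{\Delta\ge1}\ M_\Delta(S)\,(L\Delta)^{O(1)} .
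\]
All exponents depend only on $k$.
\end{theorem}

\begin{proof}
We use $\poly$ events that each hold with high probability, so we may assume that all of them hold. Theorem~\ref{thm:cover} gives a set $\mathcal A\supseteq\nu(S^+)$ at cost $\Bz\cdot\poly$. With seeds we use Lemma~\ref{lem:seed} instead. By Lemma~\ref{lem:geom}, $S^+$ is within $\eps_0/2$ of $S$. Part 3 of Theorem~\ref{thm:cover}, applied to each patch of an optimal family, then gives $|\nu(S^+)|\le M_\Delta(S)(L\Delta)^{O(1)}$ for every $\Delta$.

It remains to produce the output at cost $|\mathcal A|\cdot\poly$. The sets $P_\la$ give item 2, by (P1), (P2) and Lemma~\ref{lem:geom}.

For item 1, put $U_\la=\{z\in\tilde S:\dist(z,AP'_\la)\le\omega/4\}$. These compact sets cover $\tilde S$. Every foot that enters the definition of $U_\la$ projects to within $\omega+\eps'$ of $AP'_\la$. By Lemma~\ref{lem:trim}, its label is among the $\poly$ labels in $\bigcup_{\lb\in\Gamma(\la)}\Gamma(\lb)$. The same list contains every $\lc$ for which $U_\lc$ meets $U_\la$.

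A foot is specified by its label and $k$ parameters. The projector $\Pi(x)$ is the projector onto the kernel of the $p\times p$ matrix $A(I-f'(x)^\dagger f'(x))A^T$, which is a rational function of these parameters. So each condition defining $U_\la$ is a first-order formula of size $\poly$ in boundedly many variables. We eliminate the quantifiers and apply Lemma~\ref{lem:union}. By Lemma~\ref{lem:model}, the resulting complex is homeomorphic to $S$.

For item 3, record the component of each cell. Let $x$ be within $\eps'$ of $y\in S$. Following $\xi$ from $y$ for a time at most $\Lambda\tau$ reaches $\{\tilde m\ge0\}$, so $\tilde S$ has a point within $\Lambda\tau$ of $Ax$. Any such point is $\Theta(y')$ with $|y'-y|\le\Lambda\tau$. By Lemma~\ref{lem:kant}, $y$ and $y'$ are joined by a path in $S^+$, and the components of $S^+$ correspond to those of $S$. Hence any cell that comes this close to $Ax$ identifies the component of $y$. Since $\nu(y)\in\Gamma(x)$, Lemma~\ref{lem:trim} places the owner of such a cell within two further list steps of $\Gamma(x)$. Searching these cells costs $\poly$.
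\end{proof}

In particular, the number of components and the Euler characteristic of each are obtained within the same bounds. By Theorem~\ref{thm:smooth}, the bound $\Bz\cdot L^{O(1)}$ also holds for a random perturbation of size $4^{-L}$ of any input, degenerate or not.

\section{Conclusion and future directions}

For a fixed number of degrees of freedom, the full topology of the real solution set can be computed at a cost linear in the B\'ezout number, and poor conditioning enters only through the number of digits. Once a point on each component is known, the cost is governed by the best piecewise rational approximation of the instance. Several questions remain.

\begin{itemize}
\item \textbf{The polynomial factor.} The precision required at one level determines the Taylor order at the next, so the exponent of $L$ grows quickly with $k$. We have not optimized it, and the algorithm has not been implemented. Can the exponent be made independent of $k$?
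\item \textbf{Certification.} The algorithm is given a bound on the condition number and may fail with small probability. A deterministic version that discovers the bound for itself would be preferable.
\item \textbf{Degenerate instances.} Theorem~\ref{thm:smooth} solves a nearby instance, not the given one. Also, $\log\kappa$ can be exponential in $n$ for an input with short coefficients, and then our bound need not improve on symbolic methods.
\item \textbf{Structured systems.} The B\'ezout number enters only through the square systems of step 2. It is natural to ask whether it can be replaced by a mixed volume.
\end{itemize}

\end{document}
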